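\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Hom}{Hom}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cR{\mathcal{R}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\title[Irregularity of multiple planes]{The irregularity of multiple planes with arbitrary monodromy group}
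\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In connection with Zariski's problem on the groups of plane curves, we study the irregularity of finite covers of the complex projective plane, with no assumption on the monodromy group. We prove that an $n$-sheeted cover branched along an irreducible curve whose points have multiplicity at most $\mu$ has irregularity at most $700\,\mu\, n^9$. The bound involves neither the degree of the curve, nor the number of its singular points, nor their topological types. We also prove a version for arbitrary branch curves. As applications, we obtain degree-independent bounds for the first Betti numbers of all finite index subgroups of irreducible plane curve groups, for their virtual quotients which are free products of cyclic groups, and for Mordell--Weil ranks of isotrivial abelian varieties over $\CC(x,y)$.
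\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Goals and motivation}
This paper deals with the question of which groups occur as $\pi_1(\PP^2\setminus C)$ for a complex plane curve $C$, and of how the singularities of $C$ restrict the answer. This is the oldest instance of Serre's question on fundamental groups of smooth quasi-projective varieties. The invariants considered here are the first Betti numbers of the subgroups of finite index. In geometric terms, they are governed by the irregularities of the \emph{multiple planes} branched along $C$, that is, of the finite covers of $\PP^2$ which are unramified outside $C$.

The subject starts with Zariski~\cite{Z29,Z31}, who related the irregularity of a cyclic multiple plane to the position of the cusps of its branch curve. His formula was extended to arbitrary singularities and to abelian covers by Libgober~\cite{Li82}, Esnault~\cite{Es} and others (see~\cite{Na}). These formulas express the irregularity through superabundances of linear systems, but they do not tell how large it can be. For irreducible curves of degree $d$ with nodes and cusps this was asked in~\cite[Problem 2.1]{Li07}. Cogolludo-Agust\'{\i}n and Libgober~\cite{CL} showed that the sixfold cyclic cover has irregularity at most $\frac56d-1$, and Kloosterman~\cite{Kl} improved the coefficient of $d$. The classical theorems of de Franchis~\cite{dF} and Comessatti~\cite{Co} (see also~\cite{CC}) describe the Albanese maps of double and cyclic triple planes by means of pencils. All of these results rely on the decomposition of an abelian cover into characters.

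The relation between pencils and the fundamental group was made systematic by Arapura~\cite{Ar}. More recently, Cogolludo-Agust\'{\i}n and Elduque~\cite{CE} proved that a plane curve whose group is a free product $\FF_r*\ZZ_{m_1}*\dots*\ZZ_{m_s}$ is a union of $r+1$ members of a pencil. Such a curve has multiplicity greater than $r$ at the base points. Thus, in this extreme case, the first Betti number is controlled by the multiplicities of the curve and not by its degree.

We show that this persists for all subgroups of finite index of the group of an arbitrary irreducible curve. Before giving the general statement, let us record this case. We write $q(Y)$ for the irregularity of a desingularization of a surface $Y$.

\begin{cor}\label{cor:irreducible}
Let $C\subset\PP^2$ be an irreducible curve, of any degree, whose points have multiplicity at most $\mu$.
\begin{enumerate}[label=\rm(\roman*)]
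\item Every $n$-sheeted multiple plane $Y$ branched along $C$ satisfies $q(Y)\leq 700\,\mu\,n^9$.
\item Every subgroup $\Gamma\subset\pi_1(\PP^2\setminus C)$ of index $n$ satisfies $b_1(\Gamma)\leq 1401\,\mu\,n^9$. In particular, if $\Gamma$ surjects onto $\FF_r*\ZZ_{m_1}*\dots*\ZZ_{m_s}$, then $r\leq 1401\,\mu\,n^9$.
\end{enumerate}
\end{cor}

The monodromy of $Y$ can be any transitive permutation group. The surface $Y$ may be singular, and the singular points of $C$ may have arbitrarily large Milnor numbers. For comparison, the bound given by the Lefschetz theorem has order $nd$, and the Chern numbers of $Y$ typically have order $nd^2$.

\subsection*{Overview of the main results}
By an \emph{$n$-sheeted multiple plane} we mean a finite morphism $\pi:Y\to\PP^2$ of degree $n\geq 2$, where $Y$ is a normal irreducible surface. Its branch curve $C$ is always taken with the reduced structure. Let $Z\to\PP^2$ be the Galois closure of $\pi$, and let $G$ be its group. Besides $n$, three numbers are attached to $\pi$:
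\begin{itemize}
\item the degree $d$ of $C$;
\item the largest multiplicity $\mu$ of a point of $C$;
\item the smallest degree $d_0$ of the branch curve of a cover $Z/G'\to\PP^2$, where $G'$ runs over the proper subgroups of $G$.
\end{itemize}
One has $0<d_0\leq d$, because $\PP^2$ is simply connected. The equality $d_0=d$ holds exactly when each meridian of $C$ normally generates $G$. This is the case if $C$ is irreducible, and it is the case for any $C$ if $G$ is simple.

\begin{thm}\label{thm:main}
Every $n$-sheeted multiple plane $\pi:Y\to\PP^2$ satisfies
\[
q(Y)\leq 700\,\mu\,n^9\left(\frac{d}{d_0}\right)^4 .
\]
In particular, $q(Y)\leq 700\,\mu\,n^9$ if each meridian of the branch curve normally generates the monodromy group.
\end{thm}

The examples in Section~\ref{sec:examples} show that the linear dependence on $\mu$ is optimal, that the ratio $d/d_0$ cannot be omitted, and that the exponent of $n$ cannot be smaller than $2$.

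Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, in three steps. If $q(Y)$ is large, a combination of abelian integrals on $Y$ with polynomial coefficients of small degree has many vanishing derivatives. Its first non-vanishing derivatives form a long sequence of algebraic functions whose polar parts along $C$ are in geometric progression (Proposition~\ref{prop:chain}). We then show that such a sequence satisfies a short linear recurrence with coefficients of small degree (Proposition~\ref{prop:recurrence}). Finally, a characteristic root of the recurrence defines a foliation on an auxiliary cover of the plane, together with a function whose poles lie essentially on invariant curves. The discriminant of this function contradicts the Bogomolov--Sommese theorem (Proposition~\ref{prop:obstruction}). Characters of $G$ play no role.

The first step follows the Thue--Siegel method of auxiliary functions, and the second is an argument of Cayley--Bacharach type. The third is related to the lower bound of Dimca and Sernesi~\cite{DS} for the degree of a vector field tangent to a plane curve in terms of its log canonical threshold. Section~\ref{sec:applications} contains the proof of Corollary~\ref{cor:irreducible}, as well as applications to smooth multiple planes and to Mordell--Weil groups.

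\begin{rem}
Two natural questions are not settled here. We do not know whether the factor $\mu$ can be removed from Corollary~\ref{cor:irreducible}. Nor do we know whether, for fixed $n$ and $\mu$ and unbounded $d/d_0$, a large irregularity is always accounted for by irrational pencils on $Z$. No attempt has been made to optimize the constant or the exponent of $n$.
\end{rem}

\section{Preliminaries}\label{sec:prelim}
This section fixes the notation and collects the tools used in the proof of Theorem~\ref{thm:main}.

\subsection{Algebraic functions on a multiple plane}

\begin{notation}\label{not:basic}
We keep $\pi,Y,Z,G,C,n,d,d_0,\mu$ as in the introduction. Choose affine coordinates $x,y$ such that neither the line at infinity $\ell_\infty$ nor any line $x=\mathrm{const}$ is a component of $C$. Let $f(x,y)$ be a reduced equation of $C$. It has degree $d$, and $f_y$ does not vanish identically on any component of $C$. We set
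\[
\psi=f_x/f_y,\qquad K=\CC(x,y),\qquad L=\CC(Y),\qquad M=\CC(Z).
\]
Thus $\partial_x-\psi\,\partial_y$ is tangent to $C$.

Let $K'$ be a finite extension of $K$, and let $p:X'\to\PP^2$ be the normalization of $\PP^2$ in $K'$. We write $\Br(K')$ for the branch curve of $p$. A rational function or vector field is \emph{regular along} a prime divisor if it is regular at its generic point. It is \emph{regular over $C$} if it is regular along every component of $p^{-1}(C)$. A function $g\in K'$ \emph{has degree at most $k$} if $g=0$ or $\dv g+k\,p^*\ell_\infty\geq 0$. Finally, $V_k$ denotes the vector space of all $g\in L$ of degree at most $k$ such that $\Tr_{L/K}g=0$.
\end{notation}

A \emph{general line} $\ell$ will always be of the form $y=mx+c$ and will meet $C$ transversally at $d$ affine points. Further open conditions will be imposed when needed. We use $x$ as a coordinate on $\ell$. By Zariski's theorem~\cite{Z29}, the map $\pi_1(\ell\setminus C)\to\pi_1(\PP^2\setminus C)$ is surjective. Hence $Y_\ell=\pi^{-1}(\ell)$ is a smooth connected curve, and the intermediate covers of $Y_\ell\to\ell$ are the restrictions of the intermediate covers of $\pi$. In particular, each non-trivial one has at least $d_0$ branch points, all of them affine. Degrees of functions on $Y_\ell$ are defined as in Notation~\ref{not:basic}.

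\begin{lemma}\label{lemma:small}
Let $k\geq 0$ be an integer.
\begin{enumerate}[label=\rm(\roman*)]
\item Assume $n^2k\leq d_0$. If $\ell$ is a general line, then every function on $Y_\ell$ of degree at most $k$ and trace zero vanishes. Consequently $V_k=0$.
\item In general, $\dim V_k\leq n\binom{k+2}{2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A non-zero function $g$ of trace zero does not belong to $\CC(x)$. It therefore generates a non-trivial intermediate cover of $Y_\ell\to\ell$. If $g$ has degree at most $k$, the discriminant of its minimal polynomial is a non-zero polynomial in $x$ of degree at most $n(n-1)k<d_0$. This polynomial vanishes at all branch points of that cover, which is impossible.

(ii) The space $H^0(Y,\pi^*\cO(-1))$ is zero. For $i\geq 0$, restriction to $Y_\ell$ gives
\[
h^0(Y,\pi^*\cO(i))-h^0(Y,\pi^*\cO(i-1))\leq h^0(Y_\ell,\pi^*\cO(i))\leq ni+1\leq n(i+1).
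\]
Summing over $0\leq i\leq k$ gives the claim.
\end{proof}

\subsection{Vector fields and holomorphic forms}
Rational vector fields on $\PP^2$ are derivations of $K$, so they extend uniquely to finite extensions of $K$.

\begin{lemma}\label{lemma:lift}
Let $p:X'\to\PP^2$ be a finite morphism from a normal surface, let $E\subset X'$ be a prime divisor, and let $v$ be a rational vector field on $\PP^2$ which is regular along $p(E)$. If $p$ is unramified along $E$, then $v$ is regular along $E$. If $v$ is tangent to $p(E)$, then $v$ is regular along $E$ and tangent to $E$.
\end{lemma}

\begin{proof}
Near a general point of $E$, the map has the form $(z,w)\mapsto(z_0,w)=(z^m,w)$, with $E=\{z=0\}$. The vector fields tangent to $\{z_0=0\}$ are generated by $\partial_w$ and $z_0\partial_{z_0}=\frac1m z\partial_z$.
\end{proof}

\begin{lemma}\label{lemma:forms}
Let $\omega=a\,dx+b\,dy$, with $a,b\in L$, be a holomorphic form on a desingularization of $Y$. Then $fa,fb\in V_d$, and $a-\psi b$ is regular over $C$.
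\end{lemma}

\begin{proof}
The form $\omega$ is regular on the smooth locus of $Y$. Hence $\omega(v)$ is regular along any prime divisor along which the vector field $v$ is regular. The fields $\partial_x,\partial_y$ are regular on $\PP^2$, and the fields $f\partial_x$, $f\partial_y$, $\partial_x-\psi\partial_y$ are tangent to $C$. By Lemma~\ref{lemma:lift}, $a$ and $b$ have poles only over $C$, while $fa$, $fb$ and $a-\psi b$ are regular over $C$. Finally, the trace of $\omega$ is a holomorphic $1$-form on $\PP^2$, so it is zero.
\end{proof}

\subsection{Separating points by polynomials}
The \emph{bidegree} of a polynomial in $\CC[x,T]$ is the pair formed by its degrees in $x$ and in $T$. Bidegrees are compared componentwise.

\begin{lemma}\label{lemma:separate}
Let $F_1,F_2\in\CC[x,T]$ be non-zero polynomials which vanish on a finite set $\Sigma\subset\CC^2$. Let $s\in\Sigma$ be a point at which $F_0=\gcd(F_1,F_2)$ does not vanish. Then there is a polynomial $F$, of bidegree at most the sum of the bidegrees of $F_1$ and $F_2$, which vanishes on $\Sigma\setminus\{s\}$ but not at $s$.
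\end{lemma}

\begin{proof}
Let $A_i\subset\PP^1\times\PP^1$ be the closure of the divisor of $F_i/F_0$. The curves $A_1,A_2$ have no common component. Their intersection $W$ is a finite scheme containing $\Sigma'=\Sigma\setminus\{F_0=0\}$. In the Koszul sequence
\[
0\to\cO\to\cO(A_1)\oplus\cO(A_2)\to\mathcal I_W(A_1+A_2)\to 0
\]
one has $H^1(\cO(A_i))=0$ and $H^2(\cO)=0$. Hence $H^1(\mathcal I_W(A_1+A_2))=0$, and some section of $\cO(A_1+A_2)$ vanishes on $\Sigma'\setminus\{s\}$ but not at $s$. Its product with $F_0$ is the required polynomial.
\end{proof}

\subsection{Invariant curves of vector fields of small degree}
We use the following two known results.
\begin{itemize}
\item (Bogomolov--Sommese, see~\cite[Cor.~6.9]{EV}.) If $B$ is a reduced normal crossing divisor on a smooth projective surface $S$, then no invertible subsheaf of $\Omega^1_S(\log B)$ is big.
\item (See~\cite[Lemma 8.10]{Ko}.) If a holomorphic germ $g$ has multiplicity at most $\mu$, then $|g|^{-2c}$ is locally integrable for all $c<1/\mu$.
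\end{itemize}

The next statement is the only place where the multiplicities of $C$ are used. We write $\cT_X$ for the sheaf of derivations of $\cO_X$.

\begin{prop}\label{prop:BS}
Let $p:S'\to\PP^2$ be a finite morphism from a normal irreducible surface. Write the reduced curve $p^{-1}(C)$ as $D+D'$, where $D$ and $D'$ are reduced, possibly empty, and have no common component. Assume that a non-zero section $v$ of $\cT_{S'}\otimes p^*\cO(k)$ is tangent to $D$.

Then there is a desingularization $S\to S'$ with the following property. Let $h:S\to\PP^2$ be the induced map, let $H=h^*\ell_\infty$, and let $A$ be the divisor obtained from $h^*C$ by discarding the strict transforms of the components of $D'$. Then $A-\mu(k+3)H$ is not big.
\end{prop}

\begin{proof}
There is a log resolution $S\to S'$ of $(S',D)$ on which $v$ lifts to a section of $\cT_S(-\log B)\otimes\cO(kH)$, where $B$ is the reduced union of the exceptional curves and the strict transform of $D$; see~\cite[\S4]{GKK}. For surfaces the reason is the following. A derivation tangent to a reduced curve vanishes at the singular points of the surface and of the curve, since these are isolated. It therefore lifts to the blow-up of such a point, and by~\cite{Se} to its normalization, and it stays tangent to the total transform of the curve and to the exceptional locus. Finitely many such steps give a log resolution.

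Note that $A$ is the part of $h^*C$ supported on $B$. Let $J\geq 0$ be the divisor of the Jacobian of $h$. By the integrability statement above and the change of variables formula,
\[
\ord_E J+1\geq \frac1\mu\ord_E h^*C
\]
for every prime divisor $E\subset S$. Hence $J+B\geq\lceil A/\mu\rceil$.

The form $dx\wedge dy$ is a nowhere vanishing section of $\Omega^2_{\PP^2}(3)$. It pulls back to a section of $\Omega^2_S(\log B)\otimes\cO(3H)$ whose divisor is $J+B$. Contracting it with $v$ gives a non-zero homomorphism
\[
\cO_S\big(\lceil A/\mu\rceil-(k+3)H\big)\longrightarrow\Omega^1_S(\log B).
\]
The source is not big by the Bogomolov--Sommese theorem, so neither is $A/\mu-(k+3)H$.
\end{proof}

\section{Main theorem}\label{sec:main}
The proof of Theorem~\ref{thm:main} is organized around the following notion. We will show that long chains exist if $q(Y)$ is large, and then that long chains cannot exist.

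\begin{dfn}\label{dfn:chain}
Let $j\geq 0$ and $t\geq 1$. A \emph{$(j,t)$-chain} is a sequence $\varphi=(\varphi_0,\dots,\varphi_t)$ of elements of $L$ such that:
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $f\varphi_i\in V_{d+j}$ for $0\leq i\leq t$;
\item\label{C2} $\varphi_{i+1}-\psi\varphi_i$ is regular over $C$ for $0\leq i<t$;
\item\label{C3} $\varphi_0\neq 0$.
\end{enumerate}
For a polynomial $F=\sum F_iT^i$ of degree at most $t$ in $T$, we write $F[\varphi]=\sum F_i\varphi_i$.
\end{dfn}

\subsection{Construction of chains}

\begin{prop}\label{prop:chain}
Assume that $n^2j\leq d_0$ and that
\begin{equation}\label{eq:count}
q(Y)\binom{j+2}{2}>(t-1)\,n\binom{d+j+2}{2}.
\end{equation}
Then there exists a $(j,t)$-chain.
\end{prop}

\begin{proof}
Let $\omega_1,\dots,\omega_q$ be a basis of the holomorphic $1$-forms on a desingularization of $Y$. These forms are closed, so locally $\omega_k=du_k$. For $\alpha=(\alpha_1,\alpha_2)\in\ZZ_{\geq 0}^2$ with $|\alpha|=\alpha_1+\alpha_2\geq 1$, the derivative $\partial^\alpha u_k=\partial_x^{\alpha_1}\partial_y^{\alpha_2}u_k$ is a well defined element of $L$.

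Let $\mathcal P$ be the vector space of all tuples $P=(P_1,\dots,P_q)$ of polynomials in $x,y$ of degree at most $j$. For $P\in\mathcal P$ put
\[
\langle P,\alpha\rangle=\sum_{k}P_k\,\partial^\alpha u_k\in L,\qquad
\ord P=\min\{|\alpha|\geq 1:\langle P,\alpha\rangle\neq 0\},
\]
and let $\mathcal P_r$ be the subspace of tuples of order at least $r$. Thus $\mathcal P_1=\mathcal P$. We make three observations.

(1) \emph{A non-zero tuple has finite order.} Choose $z\in\CC^2\setminus C$ with $P(z)\neq0$, and a point $\tilde z\in Y$ above $z$. The form $\sum P_k(z)\omega_k$ is not zero, so the germ $\sum P_k(z)u_k$ at $\tilde z$ is not constant. Some derivative $\partial^\alpha$ of this germ, with $|\alpha|\geq1$, does not vanish at $\tilde z$. Its value there is $\langle P,\alpha\rangle(\tilde z)$.

(2) \emph{Differentiation lowers the order by one.} If $P\in\mathcal P_r$ and $1\leq|\alpha|<r$, then differentiating the identity $\langle P,\alpha\rangle=0$ gives
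\begin{equation}\label{eq:leibniz}
\langle\partial_xP,\alpha\rangle=-\langle P,\alpha+(1,0)\rangle,\qquad
\langle\partial_yP,\alpha\rangle=-\langle P,\alpha+(0,1)\rangle .
\end{equation}
Hence, for $r\geq2$, both derivatives lie in $\mathcal P_{r-1}$. If $\ord P=r$, then one of them has order exactly $r-1$.

(3) \emph{Let $P\in\mathcal P_r$, and put $\varphi_i=\langle P,(i,r-i)\rangle$ for $0\leq i\leq r$. These functions satisfy {\rm\ref{C1}} and {\rm\ref{C2}}, and $\varphi_0=0$ only if $P\in\mathcal P_{r+1}$.} Indeed, fix $0\leq i<r$ and let $Q=(-1)^{r-1}\partial_x^i\partial_y^{r-1-i}P\in\mathcal P$. Repeated use of~\eqref{eq:leibniz} gives
\[
\sum_kQ_k\,\omega_k=\varphi_{i+1}\,dx+\varphi_i\,dy .
\]
Therefore \ref{C1} and \ref{C2} follow from Lemma~\ref{lemma:forms}. If $\varphi_i=0$, then $\varphi_{i+1}$ is regular over $C$ by~\ref{C2}, so it belongs to $V_j$ by~\ref{C1}. By Lemma~\ref{lemma:small}(i) it is zero. Thus $\varphi_0=0$ forces all the $\varphi_i$ to vanish.

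By (3), $\mathcal P_{r+1}$ is the kernel of the linear map $\mathcal P_r\to V_{d+j}$ given by $P\mapsto f\varphi_0$. By Lemma~\ref{lemma:small}(ii) and~\eqref{eq:count}, the space $\mathcal P_t$ is not zero. By (1) and (2), there is a tuple of order exactly $t$. By (3), it yields a $(j,t)$-chain.
\end{proof}

\subsection{The recurrence satisfied by a chain}
Let $\varphi$ be a $(j,t)$-chain, and write $t=e+\tau$ with $1\leq e\leq\tau$. Consider the space of linear recurrences of order at most $e$ satisfied by $\varphi$, namely
\[
\cR=\{F\in K[T]:\ \deg_TF\leq e,\ \ (T^kF)[\varphi]=0\ \text{ for }0\leq k\leq\tau\}.
\]
If $\cR\neq0$, a \emph{minimal recurrence} is a non-zero element $\sigma\in\cR$ of the smallest possible degree in $T$, scaled so that its coefficients lie in $\CC[x,y]$ and have no common factor. By~\ref{C3}, $\deg_T\sigma\geq 1$.

\begin{lemma}\label{lemma:divides}
A minimal recurrence $\sigma$ divides every element of $\cR$ in $K[T]$.
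\end{lemma}

\begin{proof}
Let $e'=\deg_T\sigma$. Given $F\in\cR$, write $F=Q\sigma+F'$ with $\deg_TQ\leq e-e'$ and $\deg_TF'<e'$. Put $r_k=(T^kF')[\varphi]$ for $0\leq k\leq\tau$. If $k<e'$, then $T^kQ$ has degree less than $e\leq\tau$, and hence $r_k=0$. If $k+e'\leq\tau$, then $T^kF'$ has degree less than $\tau$, and hence
\[
\sum_{i=0}^{e'}\sigma_i\,r_{k+i}=(T^kF'\sigma)[\varphi]=0 .
\]
By induction all the $r_k$ vanish. So $F'\in\cR$, and $F'=0$ by minimality.
\end{proof}

\begin{prop}\label{prop:recurrence}
Let $\varphi$ be a $(j,e+\tau)$-chain, with $1\leq e\leq\tau$. Let $\beta,\delta\geq 0$ be integers such that
\begin{equation}\label{eq:recurrence}
(\beta+1)(e+1)>d,\qquad(\delta+1)(\tau+1)>d,\qquad n^2(j+\beta+\delta+1)\leq d_0 .
\end{equation}
Then $\cR\neq 0$, and the coefficients of a minimal recurrence have degree at most $\delta$.
\end{prop}

\begin{proof}
Let $\ell$ be a general line, meeting $C$ at $z_1,\dots,z_d$. We restrict the $\varphi_i$ to $Y_\ell$ and $\psi$ to $\ell$, without changing notation. We may assume that $\psi$ is regular at each $z_\nu$, and that the functions $\varphi_{i+1}-\psi\varphi_i$ are regular at all points above $z_\nu$. Then, for any $F\in\CC[x,T]$ with $\deg_TF\leq t$,
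\begin{equation}\label{eq:polar}
F[\varphi]-F(x,\psi)\,\varphi_0\quad\text{is regular above each }z_\nu .
\end{equation}
Put $s_\nu=(x(z_\nu),\psi(z_\nu))\in\CC^2$. The function $f$ is a local parameter of $\ell$ at $z_\nu$, and $f\varphi_0$ is regular above $z_\nu$. Hence~\eqref{eq:polar} shows that $F[\varphi]$ is regular above $z_\nu$ whenever $F(s_\nu)=0$.

By the first two inequalities in~\eqref{eq:recurrence}, there are non-zero polynomials $F_1,F_2\in\CC[x,T]$ vanishing at $s_1,\dots,s_d$, of bidegrees at most $(\beta,e)$ and $(\delta,\tau)$ respectively. Their greatest common divisor $\sigma_\ell$ has bidegree at most $(\delta,e)$.

We claim that $\varphi_0$ is regular above $z_\nu$ if $\sigma_\ell(s_\nu)\neq 0$. By Lemma~\ref{lemma:separate}, some $F$ of bidegree at most $(\beta+\delta,t)$ vanishes at all the points $s_1,\dots,s_d$ except $s_\nu$. The function $(x-x(z_\nu))F[\varphi]$ has no poles above the affine part of $\ell$. It has trace zero, and its degree is at most $j+\beta+\delta+1$. By Lemma~\ref{lemma:small}(i) it vanishes. Since $F(x,\psi)$ is a unit at $z_\nu$, the claim follows from~\eqref{eq:polar}.

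It follows that, for $0\leq k\leq\tau$, the function $(T^k\sigma_\ell)[\varphi]$ is regular above every $z_\nu$. It has trace zero and degree at most $j+\delta$. Using Lemma~\ref{lemma:small}(i) again,
\begin{equation}\label{eq:online}
(T^k\sigma_\ell)[\varphi]=0\ \text{ on }Y_\ell,\qquad 0\leq k\leq\tau .
\end{equation}

It remains to pass from $\ell$ to the plane. After expanding the $\varphi_i$ in a basis of $L$ over $K$, the space $\cR$ becomes the kernel of a matrix with entries in $K$. For general $\ell$, that basis restricts to a basis of $\CC(Y_\ell)$ over $\CC(x)$, the matrix keeps its rank, and a given basis of $\cR$ restricts to a basis of the kernel of the restricted matrix. By~\eqref{eq:online}, this kernel contains $\sigma_\ell\neq0$. Hence $\cR\neq0$.

Let $\sigma$ be a minimal recurrence. By Lemma~\ref{lemma:divides} and the previous paragraph, $\sigma|_\ell$ divides $\sigma_\ell$ in $\CC(x)[T]$ for general $\ell$. A general $\ell$ also avoids the finitely many common zeros of the coefficients of $\sigma$, and restriction to it preserves their degrees. By Gauss's lemma, $\sigma|_\ell$ divides $\sigma_\ell$ in $\CC[x,T]$. So these degrees are at most $\delta$.
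\end{proof}

\subsection{The characteristic foliation}

\begin{prop}\label{prop:obstruction}
Let $\varphi$ be a $(j,e+\tau)$-chain, with $1\leq e\leq\tau$. Assume that it has a minimal recurrence $\sigma$ whose coefficients have degree at most $\delta$. Then
\[
n^2\big(j+\delta+\mu(2e\delta+3)\big)>d_0 .
\]
\end{prop}

\begin{proof}
Suppose on the contrary that
\begin{equation}\label{eq:contrary}
n^2\big(j+\delta+\mu(2e\delta+3)\big)\leq d_0 .
\end{equation}

\emph{Step 1. The auxiliary cover.} Let $\theta$ be a root of $\sigma$ in an algebraic closure of $M$. Let $\sigma'\in\CC[x,y,T]$ be the irreducible factor of $\sigma$ which vanishes at $\theta$. Its coefficients have degree at most $\delta$. Let $a$ be its leading coefficient, and let $R$ be the resultant of $\sigma'$ and $\partial\sigma'/\partial T$ with respect to $T$. Then $R$ is a non-zero polynomial of degree at most $(2e-1)\delta$, and it is divisible by $a$. The normalization $p:S'\to\PP^2$ of the plane in $K(\theta)$ is \'etale over $\CC^2\setminus\{R=0\}$, and $\theta$ is regular over this open set.

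Every component of $\Br(K(\theta)\cap M)$ is a component of $C$ on which $R$ vanishes. So this curve has degree at most $2e\delta<d_0$. By the definition of $d_0$, we get $K(\theta)\cap M=K$. Consequently $\Gal(M(\theta)/K(\theta))=G$ and $L(\theta)=L\otimes_KK(\theta)$. Moreover, every field between $K(\theta)$ and $L(\theta)$ has the form $L'(\theta)$ with $K\subset L'\subset L$.

Put $F=\sigma/(T-\theta)\in K(\theta)[T]$. For a prime divisor $E\subset S'$, extend $\ord_E$ to polynomials by taking the minimum over the coefficients. By Gauss's lemma, this extension is additive on products. Since $\ord_E(T-\theta)=\min(0,\ord_E\theta)$, we obtain $\ord_EF\geq\ord_E\sigma$. Since $a$ is a coefficient of $\sigma'/(T-\theta)$, we also obtain $\ord_E(a\theta)\geq\ord_E\sigma'$. Therefore $a\theta$ and the coefficients of $F$ have degree at most $\delta$.

Let $D'$ be the sum of the components of $p^{-1}(C)$ on which neither $R$ nor $\psi-\theta$ vanishes identically. Let $D$ be the sum of the remaining components.

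\smallskip
\emph{Step 2. A vector field tangent to $D$.} Consider
\[
v=Ra\,(\partial_x-\theta\,\partial_y)=a\cdot R\,\partial_x-a\theta\cdot R\,\partial_y .
\]
By Lemma~\ref{lemma:lift}, the fields $R\,\partial_x$ and $R\,\partial_y$ are regular along all prime divisors of $S'$ over $\CC^2$, and they are tangent to those on which $R$ vanishes. The fields $\partial_x,\partial_y$ are tangent to $\ell_\infty$, so they are regular along the prime divisors over $\ell_\infty$. Since $S'$ is normal, $v$ is a section of $\cT_{S'}\otimes p^*\cO(2e\delta)$.

The field $v$ is tangent to the components of $D$ on which $R$ vanishes. Along any other component of $D$, the function $f$ is a local equation, and $v(f)=Ra\,f_y(\psi-\theta)$ vanishes. So $v$ is tangent to $D$. Let $h:S\to\PP^2$, $H$ and $A$ be given by Proposition~\ref{prop:BS}. Then
\begin{equation}\label{eq:notbig}
A-\mu(2e\delta+3)H\quad\text{is not big.}
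\end{equation}
We also write $D'$ for its strict transform in $S$. As $p$ is unramified along $D'$, we have $h^*C=A+D'$.

\smallskip
\emph{Step 3. A function with no poles over $D'$.} Let $\Phi=F[\varphi]\in L(\theta)$. Since $(T-\theta)F=\sigma$ belongs to $\cR$,
\begin{equation}\label{eq:eigen}
(T^kF)[\varphi]=\theta^k\,\Phi,\qquad 0\leq k\leq\tau+1 .
\end{equation}
Suppose that $\Phi=0$. Expand $F$ in a basis of $K(\theta)$ over $K$, which is also a basis of $L(\theta)$ over $L$. By~\eqref{eq:eigen}, all the components of $F$ belong to $\cR$. Their degrees in $T$ are less than $\deg_T\sigma$, which contradicts minimality. Hence $\Phi\neq0$. The trace of $\Phi$ over $K(\theta)$ is zero by~\ref{C1}, so $\Phi\notin K(\theta)$. By Step~1, $K(\theta,\Phi)=L'(\theta)$ for a field $K\subsetneq L'\subset L$. Put $C'=\Br(L')\subset C$. Its degree $d'$ is at least $d_0$.

By~\ref{C1} and Step~1, $f\Phi$ has degree at most $d+j+\delta$. Moreover, \eqref{eq:eigen} with $k=1$ gives
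\[
(\theta-\psi)\,\Phi=\sum_iF_i\,(\varphi_{i+1}-\psi\varphi_i).
\]
The right-hand side is regular over $C$ by~\ref{C2}, and $\theta-\psi$ is a unit along $D'$. Therefore $\Phi$ is regular along every prime divisor lying over $D'$.

\smallskip
\emph{Step 4. The discriminant of $\Phi$.} Let $n'=[L':K]$ and $N=n'(n'-1)$, so that $N+1<n^2$. Let $\Delta\in K(\theta)^*$ be the discriminant of the minimal polynomial of $\Phi$ over $K(\theta)$. The function $f^N\Delta$ has degree at most $N(d+j+\delta)$. On $S$ this reads
\begin{equation}\label{eq:disc}
\dv\Delta+N\,h^*C+N(j+\delta)H\geq 0 .
\end{equation}
Along the components of $D'$ more is true. By Step~3, $\Phi$ is integral over the local ring of such a component $E$, so $\Delta$ is regular along $E$. Suppose that $E$ lies over $C'$. Then $L'(\theta)/K(\theta)$ is ramified over $E$, because $L'/K$ is ramified over $h(E)$ and $h$ is unramified along $E$. Hence $\Delta$ vanishes along $E$.

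Let $D''$ be the sum of the components of $D'$ lying over $C'$. Combining the last paragraph with~\eqref{eq:disc}, we get
\[
\dv\Delta+NA+N(j+\delta)H\geq D''.
\]
On the other hand, $A+D''\geq h^*C'$, and $h^*C'$ is linearly equivalent to $d'H$. So
\[
(N+1)A-\big(d'-N(j+\delta)\big)H
\]
is linearly equivalent to an effective divisor. By~\eqref{eq:contrary},
\[
d'-N(j+\delta)\geq n^2\mu(2e\delta+3)>(N+1)\,\mu(2e\delta+3).
\]
Since $H$ is big, so is $A-\mu(2e\delta+3)H$. This contradicts~\eqref{eq:notbig}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Put
\[
b=\frac{d_0}{n^2},\qquad\lambda=\frac db=n^2\,\frac d{d_0}\geq 4 .
\]
We must show that $q(Y)\leq700\,\mu\,n\,\lambda^4$.

Assume first that $b<7\mu$. For a general line $\ell$, Zariski's theorem shows that $\pi_1(Y_\ell)$ surjects onto the fundamental group of a desingularization of $Y$. So $q(Y)$ is at most the genus of $Y_\ell$. By the Riemann--Hurwitz formula, this genus is at most $nd/2=n\lambda b/2<4\mu n\lambda$.

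Assume now that $b\geq7\mu$, and choose
\[
j=\beta=\Big\lfloor\frac b4\Big\rfloor,\qquad
e=\lfloor4\lambda\rfloor,\qquad
\delta=\Big\lfloor\frac b{32\mu\lambda}\Big\rfloor,\qquad
\tau=\lfloor32\mu\lambda^2\rfloor,\qquad t=e+\tau .
\]
Then $1\leq e\leq\tau$ and $t\leq33\mu\lambda^2$. Both $(\beta+1)(e+1)$ and $(\delta+1)(\tau+1)$ exceed $b\lambda=d$. Moreover,
\begin{align*}
j+\beta+\delta+1&\leq\Big(\frac12+\frac1{128}+\frac17\Big)b<b,\\
j+\delta+\mu(2e\delta+3)&\leq\Big(\frac14+\frac1{128}+\frac14+\frac37\Big)b<b .
\end{align*}
If a $(j,t)$-chain existed, Proposition~\ref{prop:recurrence} would give a minimal recurrence with coefficients of degree at most $\delta$. This is excluded by Proposition~\ref{prop:obstruction}. So there is no $(j,t)$-chain, and Proposition~\ref{prop:chain} gives
\[
q(Y)\binom{j+2}2\leq t\,n\binom{d+j+2}2 .
\]
We have $\binom{j+2}2\geq b^2/32$. Since $j\leq d/16$ and $d\geq28$, we also have $\binom{d+j+2}2\leq\frac{13}{20}d^2$. Therefore
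\[
q(Y)\leq32\cdot\frac{13}{20}\cdot33\;\mu\,n\,\lambda^4<700\,\mu\,n\,\lambda^4 .
\]
This completes the proof. \qed

\section{Applications}\label{sec:applications}

\subsection{Finite index subgroups of plane curve groups}

\begin{proof}[Proof of Corollary~\ref{cor:irreducible}]
Since $C$ is irreducible, every multiple plane branched along $C$ has $d_0=d$. This gives (i).

For (ii), the case $n=1$ is clear, because $H_1(\PP^2\setminus C;\ZZ)$ is finite. If $n\geq2$, the covering space $U$ associated with $\Gamma$ extends to a multiple plane $\pi:Y\to\PP^2$ branched along $C$. Let $\tilde Y\to Y$ be a desingularization which is an isomorphism over $U$, and let $E_1,\dots,E_m$ be the components of $\tilde Y\setminus U$. There is an exact sequence
\[
0\to H^1(\tilde Y;\QQ)\to H^1(U;\QQ)\to\bigoplus_{i}\QQ E_i\to H^2(\tilde Y;\QQ).
\]
The exceptional curves of $\tilde Y\to Y$ have linearly independent classes, and at most $n$ of the $E_i$ are not exceptional. Hence $b_1(\Gamma)\leq2q(Y)+n\leq1401\,\mu\,n^9$.
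\end{proof}

\begin{rem}
Corollary~\ref{cor:irreducible} applies to every quotient of $\pi_1(\PP^2\setminus C)$. If a group has a subgroup of index $n$ with first Betti number $r$, then any irreducible plane curve whose group surjects onto it has a point of multiplicity at least $r/(1401\,n^9)$.

The simplest case is the one considered by Zariski. For an irreducible curve with nodes and cusps, the Alexander polynomial is $(t^2-t+1)^s$. Here $s=0$ unless $6\mid d$, in which case $s$ is the irregularity of the sixfold cyclic cover~\cite{Li82,CL}. Taking $n=6$ and $\mu=2$ bounds $s$ by an absolute constant.
\end{rem}

\subsection{Smooth multiple planes}
When $Y$ is smooth, no hypothesis on the singularities of the branch curve is needed.

\begin{cor}\label{cor:smooth}
Let $\pi:Y\to\PP^2$ be an $n$-sheeted multiple plane with $Y$ smooth and with arbitrary monodromy group. Then $q(Y)\leq1400\,n^{10}(d/d_0)^4$. In particular, $q(Y)\leq1400\,n^{10}$ if the branch curve is irreducible.
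\end{cor}

\begin{proof}
It is enough to show that $\mu\leq2n$. Let $z\in C$, let $\ell$ be general among the lines through $z$, and let $J$ be the ramification divisor of $\pi$. Since $C\leq\pi_*J$, the multiplicity of $C$ at $z$ is at most $\sum_{w\in\pi^{-1}(z)}(J\cdot\pi^*\ell)_w$.

Let $n_w$ be the local degree of $\pi$ at $w$, and let $m_w$ be the Milnor number of $\pi^*\ell$ at $w$. Teissier's lemma~\cite[Prop.~II.1.2]{Te} gives $(J\cdot\pi^*\ell)_w=m_w+n_w-1$. Let $k_i$ be the multiplicities of $\pi^*\ell$ at the base points of the pencil $\{\pi^*\ell\}_{\ell\ni z}$ which are equal or infinitely near to $w$. Then $\sum k_i^2=n_w$. By Bertini's theorem, blowing up these points resolves the singularity of $\pi^*\ell$ at $w$. Milnor's formula now gives $m_w\leq\sum k_i(k_i-1)<n_w$. Since $\sum_wn_w=n$, the claim follows.
\end{proof}

\subsection{Mordell--Weil groups of isotrivial abelian varieties}
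The relation between Mordell--Weil groups over $\CC(x,y)$ and cyclic multiple planes was studied in~\cite{CL,Li13}. Theorem~\ref{thm:main} covers twists by arbitrary finite groups.

\begin{cor}
Let $\mathcal A$ be an abelian variety over $K=\CC(x,y)$. Assume that $\mathcal A$ becomes isomorphic to a complex abelian variety $\mathcal A_0$ over a Galois extension $M/K$ of degree $n\geq2$. If $\Br(M)$ is irreducible and its points have multiplicity at most $\mu$, then the image of $\mathcal A(K)$ in $\mathcal A_0(M)/\mathcal A_0(\CC)$ has rank at most $2800\,\mu\,n^9\dim\mathcal A$.
\end{cor}

\begin{proof}
Let $\tilde Z$ be a smooth projective model of $M$. The group $\mathcal A_0(M)/\mathcal A_0(\CC)$ is $\Hom(\Alb\tilde Z,\mathcal A_0)$, whose rank is at most $4\,q(\tilde Z)\dim\mathcal A_0$. Now apply Corollary~\ref{cor:irreducible}(i).
\end{proof}

\subsection{Examples}\label{sec:examples}
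The following classical families show that each of the three quantities in Theorem~\ref{thm:main} is needed.

\begin{exam}
Let $C$ be the union of $2g+2$ general members of a general pencil of curves of a given degree. Let $Y$ be the double plane branched along $C$. Then $n=2$, $d_0=d$ and $\mu=2g+2$. The surface $Y$ dominates a hyperelliptic curve of genus $g$, so $q(Y)\geq\mu/2-1$. Thus the linear dependence on $\mu$ cannot be improved.
\end{exam}

\begin{exam}
Let $B$ be a hyperelliptic curve of genus $g$, and let $Y=\mathrm{Sym}^2B\to\mathrm{Sym}^2\PP^1=\PP^2$. This is a smooth multiple plane with $n=4$ and $q(Y)=g$. Its branch curve consists of a conic and $2g+2$ of its tangent lines, so $\mu=2$. The Galois closure $B\times B$ dominates the double plane $\PP^1\times\PP^1$, which is branched only along the conic. Hence $d/d_0=g+2$. No bound in terms of $n$ and $\mu$ alone can hold for all reducible curves.
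\end{exam}

\begin{exam}
Let $B\subset\PP^2$ be a general curve of degree $n\geq3$. Let $Y$ be the surface of pairs formed by a point of $B$ and a line through it. The projection of $Y$ to the dual plane has degree $n$. It is branched along the dual curve of $B$, which is irreducible and has only nodes and cusps. Since $Y$ is ruled over $B$, we have $q(Y)=\binom{n-1}2$. So the exponent of $n$ in Corollary~\ref{cor:irreducible} cannot be smaller than $2$.
\end{exam}

\begin{thebibliography}{99}

\bibitem{Ar} D.~Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. \textbf{6} (1997), 563--597.

\bibitem{CC} F.~Catanese and C.~Ciliberto, \emph{On the irregularity of cyclic coverings of algebraic surfaces}, Geometry of complex projective varieties (Cetraro, 1990), Mediterranean Press, Rende, 1993, 89--115.

\bibitem{CE} J.I.~Cogolludo-Agust\'{\i}n and E.~Elduque, \emph{Quasi-projective varieties whose fundamental group is a free product of cyclic groups}, arXiv:2210.17282.

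\bibitem{CL} J.I.~Cogolludo-Agust\'{\i}n and A.~Libgober, \emph{Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves}, J. Reine Angew. Math. \textbf{697} (2014), 15--55.

\bibitem{Co} A.~Comessatti, \emph{Sui piani tripli ciclici irregolari}, Rend. Circ. Mat. Palermo \textbf{31} (1911), 369--386.

\bibitem{dF} M.~de Franchis, \emph{I piani doppi dotati di due o pi\`u differenziali totali di prima specie}, Rend. Accad. Lincei \textbf{13} (1904), 688--695.

\bibitem{DS} A.~Dimca and E.~Sernesi, \emph{Syzygies and logarithmic vector fields along plane curves}, J. \'Ec. polytech. Math. \textbf{1} (2014), 247--267.

\bibitem{Es} H.~Esnault, \emph{Fibre de Milnor d'un c\^one sur une courbe plane singuli\`ere}, Invent. Math. \textbf{68} (1982), 477--496.

\bibitem{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, Basel, 1992.

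\bibitem{GKK} D.~Greb, S.~Kebekus and S.J.~Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. \textbf{146} (2010), 193--219.

\bibitem{Kl} R.~Kloosterman, \emph{Cuspidal plane curves, syzygies and a bound on the MW-rank}, J. Algebra \textbf{375} (2013), 216--234.

\bibitem{Ko} J.~Koll\'ar, \emph{Singularities of pairs}, Algebraic geometry (Santa Cruz, 1995), Proc. Sympos. Pure Math. 62, Part 1, Amer. Math. Soc., 1997, 221--287.

\bibitem{Li82} A.~Libgober, \emph{Alexander polynomial of plane algebraic curves and cyclic multiple planes}, Duke Math. J. \textbf{49} (1982), 833--851.

\bibitem{Li07} A.~Libgober, \emph{Problems in topology of the complements to plane singular curves}, Singularities in geometry and topology, World Scientific, 2007, 370--387.

\bibitem{Li13} A.~Libgober, \emph{On Mordell--Weil groups of isotrivial abelian varieties over function fields}, Math. Ann. \textbf{357} (2013), 605--629.

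\bibitem{Na} D.~Naie, \emph{Mixed multiplier ideals and the irregularity of abelian coverings of the projective plane}, arXiv:0905.4936.

\bibitem{Se} A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966), 167--173.

\bibitem{Te} B.~Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque \textbf{7--8} (1973), 285--362.

\bibitem{Z29} O.~Zariski, \emph{On the problem of existence of algebraic functions of two variables possessing a given branch curve}, Amer. J. Math. \textbf{51} (1929), 305--328.

\bibitem{Z31} O.~Zariski, \emph{On the irregularity of cyclic multiple planes}, Ann. of Math. (2) \textbf{32} (1931), 485--511.

\end{thebibliography}

\end{document}
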